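\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\Sing}{\mathcal S}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Chemotactic Collapse and Mass Quantization for Parabolic-Parabolic Patlak-Keller-Segel in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that at a finite blow-up time, a solution of the parabolic-parabolic Patlak-Keller-Segel system in $\R^2$ converges to an integrable density plus finitely many Dirac masses, each an integer multiple of $8\pi$. We assume no symmetry, no bound on the mass and no blow-up rate, and the relaxation time of the chemical is arbitrary. Outside a set of times of logarithmic density zero, the solution resolves in $L^1$ into a fixed profile and a sum of concentrating stationary states. Quantization also holds in bounded domains, with unit $4\pi$ on the boundary. Results of this kind were known for the parabolic-elliptic simplification. For the full system, Nagai, Senba and Suzuki had obtained a lower bound for the mass at isolated blow-up points. The main step is a logarithmic lower bound on the free energy, which we deduce from a pointwise lower bound on the density.
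\end{abstract}

\tableofcontents

\section{Introduction}
This paper describes the singularities that can form in finite time in the two-dimensional parabolic-parabolic Patlak-Keller-Segel (PKS) model,
\begin{equation}\label{PKS}
\left\{\begin{array}{l}
u_t+\nabla\cdot(u\nabla c)=\Delta u,\\
\tau c_t=\Delta c-\kappa c+u,
\end{array}\right.
\end{equation}
where $\tau>0$ and $\kappa\ge0$. Here $u$ is the density of a population of cells which diffuse and climb the gradient of a chemical $c$. The cells secrete the chemical, which in turn diffuses and decays \cite{KS}. Setting $\tau=0$ gives the parabolic-elliptic system.

When $\kappa=0$, the parabolic scaling of \eqref{PKS} preserves the mass $M=\int u$, and there is a family of stationary densities of mass $8\pi$,
\begin{equation*}
Q_{\lambda,y}(x)=\frac{8\lambda^2}{(\lambda^2+|x-y|^2)^2},\qquad \lambda>0,\ y\in\R^2,
\end{equation*}
which we call \emph{bubbles}. Solutions in the plane are global if $M<8\pi$ \cite{CC,Miz13}, and Hosono \cite{Hosono} recently proved the same for $M=8\pi$. For larger mass, blow-up can occur in finite time \cite{HV,Schweyer,Miz20}. Nanjundiah \cite{Nan} and Childress and Percus \cite{CP} predicted that blow-up takes the form of Dirac masses, a phenomenon known as \emph{chemotactic collapse}.

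For the parabolic-elliptic system, the relation between atoms and regularity is well understood. Bedrossian and Masmoudi \cite{BM} proved that every finite non-negative measure whose atoms are smaller than $8\pi$ generates a unique local mild solution. In the other direction, Senba and Suzuki \cite{SS} showed that blow-up produces finitely many atoms, of mass at least $8\pi$ at interior points. The quantization of these masses is a main theme of Suzuki's monograph \cite{Suzuki}, and Chen, Li and Wang \cite{CLW} prove that they are multiples of $8\pi$. The value $16\pi$ does occur \cite{CGMN}, and the radial dynamics are classified in \cite{BC}.

Much less is known for $\tau>0$. Herrero and Vel\'azquez \cite{HV} and Schweyer \cite{Schweyer} constructed radial solutions which concentrate one bubble, and Mizoguchi \cite{Miz16} proved that radial blow-up is of type II. Without symmetry, the closest earlier work is that of Nagai, Senba and Suzuki \cite{NSS} in bounded domains. They proved that an \emph{isolated} blow-up point carries an atom of mass at least $8\pi$ (or $4\pi$ on the boundary), and that all blow-up points are isolated \emph{if} the free energy stays bounded. We prove that collapse always occurs and that the masses are always quantized. To our knowledge, quantization is new even for radial solutions.

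Three features separate \eqref{PKS} from the parabolic-elliptic case.
\begin{itemize}
\item[(a)] For $\tau=0$, a symmetrization of the nonlinearity bounds $\frac{d}{dt}\int\varphi u$ in terms of the mass alone. For $\tau>0$ the chemical remembers the past and this bound is lost. It is not clear a priori that $u(t)$ has a limit at the blow-up time.
\item[(b)] The second moment does not satisfy a closed identity. For large $\tau$ there are even spreading self-similar solutions of mass greater than $8\pi$ \cite{BCD}.
\item[(c)] The free energy could tend to $-\infty$ at an uncontrolled rate. Its dissipation at one instant does not obviously control it: formally, two very thin bubbles close to each other have very negative energy, yet they move slowly and dissipate little.
\end{itemize}

Our approach is to overcome (c) and then use the energy in place of the missing identities. We show that the density cannot be very small, even close to a singularity. A thin bubble is therefore surrounded by cells falling into it, and their dissipation limits how thin it can be. As a result the energy is controlled by the logarithm of a time-averaged dissipation.

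Several ingredients come from earlier work. Winkler \cite{Win13} bounded the energy by a power of the dissipation in order to prove radial blow-up in higher dimensions. Functionals which couple a power of $u$ with a function of $c$ are used in the theory of generalized solutions \cite{LW,Win20}. Our analysis at a fixed time follows the scheme of Brezis and Merle \cite{BrM} and Li and Shafrir \cite{LS} for the Liouville equation. The final rescaling, in which the strong maximum principle removes the diffuse mass, is adapted from the parabolic-elliptic theory \cite{Suzuki,CLW}.

\subsection{Results}
\begin{definition}[Solution]\label{def:sol}
Let $u_0\in L^1\cap L^\infty$ and $c_0\in H^1\cap W^{1,\infty}$ be non-negative, with $M=\int u_0>0$ and $u_0\log\jap{x}\in L^1$. By the \emph{solution} of \eqref{PKS} we mean the maximal solution of the Duhamel equations with $u\in L^\infty_{loc}([0,T);L^1\cap L^\infty)$. We say that it \emph{blows up in finite time} if $T<\infty$.
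\end{definition}

We take for granted the standard local theory (see \cite{CC,Miz13}, and \cite{NSY} for bounded domains). The solution is unique, and it is smooth with bounded derivatives on compact subintervals of $(0,T)$. It conserves mass and satisfies $u>0$, $c\ge0$. If $T<\infty$, then $\norm{u(t)}_\infty$ is unbounded. The \emph{free energy}
\begin{equation*}
\F(t)=\int u\log u-\int uc+\frac12\int|\nabla c|^2+\frac\kappa2\int c^2
\end{equation*}
is finite for $t<T$ and satisfies
\begin{equation}\label{energy}
\F(t)+\int_0^t\!\!\int\left(u|\nabla\log u-\nabla c|^2+\tau c_t^2\right)=\F(0).
\end{equation}
We say that $\mathcal T\subset(0,T)$ has \emph{logarithmic density one} if $\int_{\mathcal T\cap(0,t)}(T-t')^{-1}dt'\sim\log\frac1{T-t}$ as $t\nearrow T$.

\begin{theorem}\label{thm:plane}
Let $\tau>0$ and $\kappa\geq0$, and let $(u,c)$ be a solution of \eqref{PKS} in $\R^2$ which blows up at a finite time $T$. Then there are a non-empty finite set $\Sing$, positive integers $(k_z)_{z\in\Sing}$ and a function $u^*\in L^1$, continuous and positive outside $\Sing$, with the following properties.
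\begin{itemize}
\item[(i)] As $t\nearrow T$, $u(t)\to u^*$ locally uniformly outside $\Sing$, and against bounded continuous functions
\begin{equation*}
u(t)\rightharpoonup u^*+\sum_{z\in\Sing}8\pi k_z\,\delta_z .
\end{equation*}
\item[(ii)] $\F(t)\ge-C\log\frac{2T}{T-t}$ for some constant $C$ and all $t<T$.
\item[(iii)] Let $z_1,\dots,z_k$ list the points of $\Sing$, each $z$ repeated $k_z$ times. There are a set $\mathcal T$ of logarithmic density one and parameters $\lambda_j(t)$, $x_j(t)$ such that, as $t\nearrow T$ in $\mathcal T$,
\begin{equation}\label{resolution}
\Big\|u(t)-u^*-\sum_{j=1}^kQ_{\lambda_j,x_j}\Big\|_1+\sum_j\left(\frac{\lambda_j}{\sqrt{T-t}}+|x_j-z_j|\right)+\sum_{i\ne j}\frac{\lambda_j}{|x_i-x_j|}\to0.
\end{equation}
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:plane}:
\begin{itemize}
\item[(i)] $M>8\pi\sum k_z$. In particular, if $M\le16\pi$ there is exactly one blow-up point, and its mass is $8\pi$.
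\item[(ii)] The blow-up is of type II, that is, $\limsup_{t\nearrow T}(T-t)\norm{u(t)}_\infty=\infty$.
\item[(iii)] If $u_0$ and $c_0$ are radial, then the singular part of the limit is exactly $8\pi\delta_0$, whatever the value of $M$.
\end{itemize}
\end{corollary}

Part (i) of the corollary recovers global existence for $M\le 8\pi$ in the class of Definition \ref{def:sol}. The collapse problem was originally posed in bounded domains, and there we prove the following.

\begin{theorem}\label{thm:domain}
Let $\Omega\subset\R^2$ be a smooth bounded domain. Let $(u,c)$ be a solution of \eqref{PKS} in $\Omega$, with $\partial_\nu u=\partial_\nu c=0$ on $\partial\Omega$, which blows up at a finite time $T$. Then (i) and (ii) of Theorem \ref{thm:plane} hold in $\overline\Omega$, with $8\pi k_z$ replaced by $4\pi k_z$ when $z\in\partial\Omega$.
\end{theorem}

\begin{remark}
We do not know whether \eqref{resolution} holds without an exceptional set of times, nor whether $k_z\ge2$ actually occurs when $\tau>0$.
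\end{remark}

\subsubsection*{Notation and Conventions}
We write $\norm{\cdot}_q$ for the $L^q$ norm, $\jap{x}=(1+|x|^2)^{1/2}$ and $\log_+=\max(\log,0)$. Balls are denoted by $B_r(x)$, with $B_r=B_r(0)$, and backward cylinders by $\Cyl_r(t,x)=(t-r^2,t)\times B_r(x)$. The constant $C$ may change from line to line, and $f\lesssim g$ means $f\le Cg$. Constants may depend on $\tau$, $\kappa$, $T$ and the initial data, but never on $t<T$ or on the center of a ball. Vague convergence of measures means convergence against compactly supported continuous functions.

\section{Preliminaries}
From now on $T<\infty$, and except in \S\ref{sec:domain} we work in $\R^2$. After moving the origin of time forward, we may assume that the solution is smooth up to $t=0$. By Aronson's Gaussian lower bound for equations with bounded drift \cite{Aronson}, we may also assume that
\begin{equation}\label{gauss}
u_0(x)\ge C^{-1}e^{-C|x|^2}.
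\end{equation}
Let $\B(x)=-x/(2\pi|x|^2)$ and define
\begin{equation*}
J=\nabla\log u-\nabla c,\qquad g=\tau c_t+\kappa c,\qquad h=\nabla c-\B*u.
\end{equation*}
Then $u_t=\nabla\cdot(uJ)$ and $-\Delta c=u-g$, and at each time
\begin{equation}\label{static}
\nabla\log u=\B*u+h+J.
\end{equation}
The dissipation and its time integral are measured by
\begin{equation*}
\D(t)=1+\int u|J|^2+\int g^2,\qquad E(t)=1+\int_0^t\D .
\end{equation*}

\begin{proposition}[Properties of the chemical]\label{prop:c}
For $t<T$, $x_0\in\R^2$ and $0<r\le1$ the following hold.
\begin{itemize}
\item[(i)] $\norm{c}_q\lesssim q$ for $q\ge2$, and $\int_{B_1(x_0)}e^{b_*c}\lesssim1$ for some fixed $b_*>0$.
\item[(ii)] $\int_{B_r(x_0)}|\nabla c|\lesssim r$, and $|\nabla c|\le C+V$ with $\norm{V}_{3/2}\lesssim1$.
\item[(iii)] $\norm{\nabla h}_{L^2(B_r(x_0))}+r^{-1}\norm{h}_{L^2(B_r(x_0))}\lesssim\sqrt{\D}+r^{-1}$.
\end{itemize}
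\end{proposition}

By \eqref{energy} and the bound on $\norm{c}_2$,
\begin{equation}\label{EF}
C^{-1}E(t)\le1+\F(0)-\F(t)\le CE(t).
\end{equation}
The equation $u_t=\nabla\cdot(uJ)$ gives, for bounded Lipschitz $\varphi$ and $t<t'<T$,
\begin{equation}\label{flux}
\left|\int\varphi\,(u(t')-u(t))\right|\le\sqrt M\,\norm{\nabla\varphi}_\infty\int_t^{t'}\sqrt{\D}.
\end{equation}
Finally, multiply \eqref{static} by $uX$, where $X$ is a smooth compactly supported vector field, and symmetrize as in \cite{SS}. This gives the virial identity
\begin{equation}\label{virial}
\frac1{4\pi}\iint K_X(x,y)u(x)u(y)-\int u\,\nabla\cdot X=\int u\,(h+J)\cdot X,
\end{equation}
where
\begin{equation*}
K_X(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2},\qquad |K_X|\le\norm{\nabla X}_\infty .
\end{equation*}

\subsection{Outline for the proof of Theorem \ref{thm:plane}}
Define the backward maximal function
\begin{equation*}
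N(t)=\D(t)+\sup_{0<s\le t}\frac1s\int_{t-s}^t\D\ \ge1 .
\end{equation*}
The first step bounds the density from below by a power of $N$.

\begin{proposition}[Lower bound on the density]\label{prop:lower}
For $T/2\le t<T$ and $x\in\R^2$,
\begin{equation*}
u(t,x)\ge C^{-1}N(t)^{-C}e^{-C|x|^2}.
\end{equation*}
\end{proposition}

With this bound, the dissipation controls $J$ in unweighted $L^2$. We deduce that the entropy is at most a power of $N$, and then that balls of polynomially small radius carry a mass of at most $8\pi$, up to a polynomially small error. The sharp logarithmic Hardy-Littlewood-Sobolev (HLS) inequality turns this into $E\lesssim1+\log N$, which can be integrated.

\begin{proposition}[Energy bound]\label{prop:energy}
For all $t<T$ we have $E(t)\lesssim\log\frac{2T}{T-t}$.
\end{proposition}

By \eqref{flux}, this makes $u(t)$ converge as $t\nearrow T$. It also shows that $(T-t)\D(t)$ is bounded at most times. At such times the parabolically rescaled densities are almost stationary in the following sense.

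\begin{definition}
Let $u_n\in L^1\cap L^\infty(\R^2)$ be non-negative and bounded in $L^1$. The sequence is \emph{almost stationary} if for every $R$ and all large $n$, $u_n$ is positive and Lipschitz on $B_R$ and satisfies \eqref{static} there, with fields $h_n$, $J_n$ such that
\begin{equation*}
\limsup_{n\to\infty}\left(\norm{h_n}_{H^1(B_R)}^2+\int_{B_R}u_n|J_n|^2\right)<\infty .
\end{equation*}
\end{definition}

\begin{proposition}[Quantization at a fixed time]\label{prop:static}
Let $u_n$ be almost stationary and converge vaguely to $\mu$, and let $z$ be an atom of $\mu$. Then $\mu(\{z\})=8\pi k$ for an integer $k\geq1$. Moreover, along a subsequence there are $x_n^j\to z$ and $\lambda_n^j\to0$, for $1\le j\le k$, such that
\begin{equation*}
(\lambda_n^j)^2u_n(x_n^j+\lambda_n^j\,\cdot)\to Q_{1,0}\ \text{ in }L^1_{loc},\qquad\frac{\lambda_n^j}{|x_n^i-x_n^j|}\to0\quad(i\ne j).
\end{equation*}
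\end{proposition}

It then remains to show that the rescaled limit has no diffuse part. Section \ref{sec:main} proves Propositions \ref{prop:lower} and \ref{prop:energy} and completes the proof of Theorem \ref{thm:plane}. Section \ref{sec:domain} treats bounded domains. Proposition \ref{prop:c} and the estimates of \S\ref{sec:linear} are proved in Appendix \ref{apx:linear}, and Proposition \ref{prop:static} in Appendix \ref{apx:static}.

\subsection{Requisite Linear Estimates}\label{sec:linear}
We use two classical facts about non-negative weak solutions of $v_t=\nabla\cdot(\nabla v-vb)$ with $b$ bounded \cite{AS}. Bounded solutions satisfy interior H\"older estimates, and the parabolic Harnack inequality holds. Both are valid up to the top of a cylinder. In particular, if $v$ vanishes at a point, then it vanishes on a backward cylinder at that point.

\begin{proposition}[$\epsilon$-regularity]\label{prop:eps}
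There is $\epsilon_1>0$ with the following property. Let $r\le1$ and $r^2\le t_0\le T$. If $\int_{B_r(x_0)}u(t)\le\epsilon_1$ for all $t\in(t_0-r^2,t_0)$, then $u\lesssim r^{-2}$ and $|\nabla c|\lesssim r^{-1}$ on $\Cyl_{r/4}(t_0,x_0)$.
\end{proposition}

The next proposition concerns the adjoint of the operator $\partial_t-\Delta+\nabla c\cdot\nabla$. Its drift points away from concentrations of $u$, which is why the bounds do not depend on the size of $u$.

\begin{proposition}[Adjoint equation]\label{prop:adjoint}
There is $\epsilon_2\in(0,T/2)$ with the following property. Let $T/2\le t<T$ with $N=N(t)<\infty$, and put $s_0=\epsilon_2/N$. Let $\phi$ solve
\begin{equation*}
\phi_s=\Delta\phi+\nabla\cdot(\phi\nabla c(t-s)),\qquad0<s\le s_0,
\end{equation*}
where $\phi(0)$ is a smooth probability density supported in $B_{1/2}(x_0)$. Then $\phi(s)$ is a probability density and, uniformly in $\phi(0)$,
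\begin{equation*}
\norm{\phi(s_0)}_2\lesssim\sqrt N,\qquad\int_0^{s_0}\!\!\int\phi(s)|g(t-s)|\lesssim1,\qquad\int_{|x-x_0|>1}\phi(s_0)\le\frac12 .
\end{equation*}
\end{proposition}

\section{Collapse and Quantization: Proof of Theorem \ref{thm:plane}}\label{sec:main}

\subsection{Proof of Proposition \ref{prop:lower}}
For $0<\delta\le1$ put $\ell=\log(u+\delta)$ and $\theta=u/(u+\delta)\in[0,1]$. Then
\begin{equation}\label{ell}
\ell_t=\Delta\ell+|\nabla\ell|^2-\nabla\ell\cdot\nabla c-\theta\Delta c,\qquad\nabla\theta=(1-\theta)\nabla\ell .
\end{equation}
We begin with an averaged lower bound, which does not involve the dissipation.

\begin{lemma}\label{lem:neg}
There is $a>0$ such that $\int_{B_1(x_0)}u(t)^{-a}\lesssim e^{C|x_0|^2}$ for all $t<T$ and $x_0\in\R^2$.
\end{lemma}
\begin{proof}
Let $b(t)=b_*e^{-\kappa(T-t)/\tau}$, so that $(bc)_t=\frac b\tau(\Delta c+u)\ge\frac b\tau\Delta c$. For $0<\alpha\le1$ define $W=e^{-\alpha\ell-bc}$. By \eqref{ell},
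\begin{equation*}
W_t\le W\left[-\alpha\Delta\ell-\alpha|\nabla\ell|^2+\alpha\nabla\ell\cdot\nabla c-\left(\tfrac b\tau-\alpha\theta\right)\Delta c\right].
\end{equation*}
Multiply by a Gaussian weight $\varphi(t,x)$ and integrate by parts, using $\nabla W=-W(\alpha\nabla\ell+b\nabla c)$. With $\beta=b+\frac b\tau-(1+\alpha)\theta$, we find
\begin{align*}
\int\varphi W_t\le{}&-\int\varphi W\left[\alpha(1+\alpha)|\nabla\ell|^2+\alpha\beta\,\nabla\ell\cdot\nabla c+b\left(\tfrac b\tau-\alpha\theta\right)|\nabla c|^2\right]\\
&+\int W\,\nabla\varphi\cdot\left[\alpha\nabla\ell+\left(\tfrac b\tau-\alpha\theta\right)\nabla c\right].
\end{align*}
The function $\beta$ is bounded and $b$ is bounded below. Hence, for small $\alpha$, we have $0\le\frac b\tau-\alpha\theta\le\frac b\tau$, and the first bracket is at least $\frac\alpha2|\nabla\ell|^2+\frac{b^2}{2\tau}|\nabla c|^2$. Young's inequality gives
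\begin{equation*}
\frac d{dt}\int\varphi W\le\int W\left(\varphi_t+C_1\frac{|\nabla\varphi|^2}{\varphi}\right),\qquad C_1=\frac12+\frac1{2\tau}.
\end{equation*}
The right side vanishes for $\varphi=\exp\big(-|x|^2/(4C_1(2T-t))\big)$. By \eqref{gauss}, $\int\varphi(0)u_0^{-\alpha}<\infty$ if $\alpha$ is small. Letting $\delta\to0$, we obtain $\int\varphi u^{-\alpha}e^{-bc}\lesssim1$ on $[0,T)$. The lemma follows with $a=\alpha/2$, from the Cauchy-Schwarz inequality and Proposition \ref{prop:c} (i).
\end{proof}

Now fix $t$ and $x_0$, with $N=N(t)<\infty$, and let $\phi$ be as in Proposition \ref{prop:adjoint}. Since $-\theta\Delta c=\theta(u-g)\ge-|g|$, equation \eqref{ell} gives $\ell_t-\Delta\ell+\nabla c\cdot\nabla\ell\ge-|g|$. Therefore $\frac d{ds}\int\phi(s)\ell(t-s)\le\int\phi|g|$, and so
\begin{equation*}
-\int\phi(0)\ell(t)\le C-\int\phi(s_0)\ell(t-s_0)\le C+\frac12\log\frac1\delta+\int_{B_1(x_0)}\phi(s_0)\log_+\frac1{u(t-s_0)}.
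\end{equation*}
By Jensen's inequality, the Cauchy-Schwarz inequality and Lemma \ref{lem:neg}, the last integral is at most
\begin{equation*}
\frac2a\log\left(1+\norm{\phi(s_0)}_2\Big(\int_{B_1(x_0)}u(t-s_0)^{-a}\Big)^{1/2}\right)\lesssim1+\log N+|x_0|^2 .
\end{equation*}
Let $\phi(0)$ tend to $\delta_{x_0}$. We obtain $u(t,x_0)+\delta\ge e^{-L}\sqrt\delta$, where $L=C(1+\log N+|x_0|^2)$ does not depend on $\delta$. The choice $\sqrt\delta=e^{-L}/2$ gives $u(t,x_0)\ge e^{-2L}/4$. \qed

\subsection{Proof of Proposition \ref{prop:energy}}\label{sec:energy}
The sharp logarithmic HLS inequality \cite{CL,Beckner} states that for bounded, compactly supported $f\ge0$ of mass $m>0$,
\begin{equation}\label{HLS}
\iint f(x)f(y)\log\frac1{|x-y|}\le\frac m2\int f\log f+\frac{m^2}2(1+\log\pi-\log m).
\end{equation}
We need a version in which only the local mass appears. The weight $\varphi$ below is used only in \S\ref{sec:domain}.

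\begin{lemma}\label{lem:HLS}
Let $f\in L^1\cap L^\infty$ be non-negative, let $0<r\le1$, and suppose that $\int_{B_r(x)}f\le m$ for all $x$. If $0\le\varphi\le1$ is Lipschitz, then
\begin{equation*}
\iint\varphi(x)f(x)f(y)\log_+\frac1{|x-y|}\le\frac m2\int\big(\varphi+r\norm{\nabla\varphi}_\infty\big)f\log_+f+C\log\frac2r,
\end{equation*}
where $C$ depends only on an upper bound for $\norm f_1$.
\end{lemma}
\begin{proof}
Let $A$ be a square of side $r/2$. Applying \eqref{HLS} to $f\mathbf 1_A$ gives
\begin{equation*}
\iint_{A\times A}f(x)f(y)\log_+\frac1{|x-y|}\le\frac m2\int_Af\log_+f+C\int_Af .
\end{equation*}
Multiply by $\max_A\varphi$, sum over a grid of such squares, and average over translations of the grid. Two points $x,y$ lie in different squares with probability at most $\min(1,4|x-y|/r)$. The product of this quantity with $\log_+\frac1{|x-y|}$ is at most $C\log\frac2r$.
\end{proof}

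Write $H(t)=\int u\log_+u$.

\begin{lemma}\label{lem:EH}
If $0<r\le1$ and $\int_{B_r(x)}u(t)\le m$ for all $x$, then
\begin{equation}\label{EH}
C^{-1}E(t)+\left(1-\frac m{8\pi}\right)H(t)\le C\log\frac2r .
\end{equation}
\end{lemma}
\begin{proof}
Let $G$ be the kernel of $(1-\Delta)^{-1}$, so that $G(x,y)\le\frac1{2\pi}\log_+\frac1{|x-y|}+C$. Minimizing the quadratic form in $c$ and using $\norm c_2\lesssim1$, we get
\begin{equation}\label{Green}
\F\ge\int u\log u-\frac12\iint G(x,y)u(x)u(y)-C .
\end{equation}
Splitting according to whether $u\ge\jap x^{-3}$, and applying \eqref{flux} to truncations of $\log\jap x$, we have
\begin{equation*}
\int u\log_+\frac1u\le C+3\int u\log\jap x\lesssim\sqrt E .
\end{equation*}
Lemma \ref{lem:HLS} with $\varphi=1$ now gives $\F\ge(1-\frac m{8\pi})H-C\sqrt E-C\log\frac2r$. Combine this with \eqref{EF} and absorb $\sqrt E$.
\end{proof}

The next lemma bounds the excess of mass over $8\pi$. The power rate in $r$ is essential, since the excess will be multiplied by $H$.

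\begin{lemma}\label{lem:excess}
There is $\gamma>0$ such that for $t<T$, $x_0\in\R^2$ and $0<r\le1$,
\begin{equation*}
\int_{B_r(x_0)}u\le8\pi+CSr^\gamma,\qquad\text{where }S=1+\int_{B_1(x_0)}u(|h|+|J|).
\end{equation*}
\end{lemma}
\begin{proof}
Take $x_0=0$ and write $m(R)=\int_{B_R}u$. We may assume that $r$ is small and $m(r)>8\pi$. For $r\le R\le1$ apply \eqref{virial} with $X=x\chi(x/R)$, where $\chi$ is a cut-off supported in $B_1$ and equal to $1$ on $B_{1/2}$. The kernel $K_X$ is bounded. It equals $1$ on $B_{R/2}\times B_{R/2}$ and vanishes if both points are outside $B_R$. If $x\in B_{R/2}$ and $y\notin B_R$, then $|K_X|\le2|x|/R$. Since the mass of $B_R\setminus B_{R/2}$ is at most $2\int_{B_R}u|x|/R$, it follows that
\begin{equation*}
m(R)\,(m(R)-8\pi)\lesssim\int_{B_R}u\frac{|x|}R+RS .
\end{equation*}
Put $e(R)=m(R)-8\pi$, which is positive and non-decreasing for $R\ge r$. Let $L\ge2$ and $R\ge Lr$, and split the integral at the radii $r$ and $R/L$. For some $C_0\ge1$ independent of $L$,
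\begin{equation*}
e(R)\le C_0\left(\frac{Mr}R+\frac{e(R)}L+e(R)-e(R/L)+RS\right).
\end{equation*}
With $L=2C_0$ this becomes
\begin{equation*}
e(R/L)\le\left(1-\frac1{2C_0}\right)e(R)+\frac{Mr}R+RS .
\end{equation*}
Iterate from $R=r^{1/3}$ until $R$ drops below $r^{2/3}$. The number of steps is comparable to $\log\frac1r$, and each error term is at most $CSr^{1/3}$. Hence $e(r)\lesssim Sr^\gamma$.
\end{proof}

We can now compare the energy with the dissipation.

\begin{lemma}\label{lem:EN}
There is $t_1<T$ such that $E(t)\lesssim1+\log N(t)$ for $t_1\le t<T$.
\end{lemma}
\begin{proof}
\emph{Step 1: location of the mass.} Let $t_1\ge T/2$ be chosen later; the constants $C$ will not depend on it. Choose $R_1$ such that $\int_{|x|>R_1}u(t_1)\le1$. Fix $t\ge t_1$ with $N(t)<\infty$, and set
\begin{equation*}
R=R_1+\sqrt{M(T-t_1)E(t)},\qquad P=2N(t)e^{R^2}.
\end{equation*}
Applying \eqref{flux} to a function which rises linearly from $0$ at $|x|=R_1$ to $1$ at $|x|=R$, we get $\int_{|x|>R}u(t)\le2$. Since $P\ge2$, multiplicative constants can be absorbed into powers of $P$. Thus $u(t)\ge P^{-C}$ on $B_{R+2}$ by Proposition \ref{prop:lower}. Together with Proposition \ref{prop:c} (iii), this gives
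\begin{equation}\label{JL2}
\norm J_{L^2(B_1(x_0))}+\norm h_{L^2(B_1(x_0))}\le P^C\qquad\text{for }|x_0|\le R+1 .
\end{equation}

\emph{Step 2: a polynomial bound on the entropy.} Suppose that $r\le1/2$ and $\int_{B_r(x_0)}u>6\pi$. Then $|x_0|\le R+1$. Let $\bar\ell(\rho)$ be the mean of $\log u$ on $\partial B_\rho(x_0)$. The mean of the radial component of $\B*u$ on this circle is $-(2\pi\rho)^{-1}\int_{B_\rho(x_0)}u$. Integrating \eqref{static} in the radial direction and using \eqref{JL2}, we find for $r\le\rho\le1$ that
\begin{align*}
\bar\ell(\rho)&\ge\bar\ell(1)+3\log\frac1\rho-\frac1{2\pi}\int_{\rho<|x-x_0|<1}\frac{|h|+|J|}{|x-x_0|}\\
&\ge-C\log P+3\log\frac1\rho-P^C\sqrt{\log\frac1\rho}.
\end{align*}
By Jensen's inequality, $M\ge\int_r^{2r}2\pi\rho\,e^{\bar\ell(\rho)}d\rho$. Hence $\log\frac1r\le C\log P+P^C\sqrt{\log\frac1r}$, which implies $\log\frac1r\le P^C$. So there is a radius $r=\exp(-P^C)$ for which all balls have mass at most $6\pi$. Lemma \ref{lem:EH} gives
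\begin{equation}\label{Hbound}
H(t)\le P^C .
\end{equation}

\emph{Step 3: a logarithmic bound on the energy.} Let $x_0\in\R^2$. By Trudinger's inequality, $\exp(|h|/\norm h_{H^1(B_1(x_0))})$ has a bounded integral over $B_1(x_0)$. Using $ab\le a\log_+a+e^b$ for $a,b\ge0$, we obtain
\begin{equation*}
\int_{B_1(x_0)}u|h|\lesssim\norm h_{H^1(B_1(x_0))}(1+H)\le P^C .
\end{equation*}
Also $\int u|J|\le\sqrt{M\D}$. Thus $S\le P^C$ in Lemma \ref{lem:excess}. By \eqref{Hbound}, there is a radius $r=P^{-C}$ for which all balls have mass at most $8\pi+(1+H)^{-1}$. A second application of Lemma \ref{lem:EH} gives
\begin{equation*}
E(t)\le C\log P\le C\left(1+\log N(t)+R_1^2+(T-t_1)E(t)\right).
\end{equation*}
We now fix $t_1$ so close to $T$ that the last term is absorbed.
\end{proof}

To finish the proof of Proposition \ref{prop:energy}, we may assume that $E$ is unbounded. For large integers $j$, define $t^j$ by $E(t^j)=j$, so that $t^j\nearrow T$. On $[t^j,t^{j+1}]$ we have $N\gtrsim e^{j/C}$ by Lemma \ref{lem:EN}. On the other hand, the Hardy-Littlewood maximal inequality gives
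\begin{equation*}
\left|\{t\le t^{j+1}:N(t)>\Lambda\}\right|\lesssim\frac{E(t^{j+1})}{\Lambda}\qquad(\Lambda>0).
\end{equation*}
Therefore $t^{j+1}-t^j\lesssim je^{-j/C}$. Summing, we get $T-t^j\lesssim e^{-j/(2C)}$, which proves the proposition. \qed

\subsection{Final Step of Theorem \ref{thm:plane}}\label{sec:final}
Part (ii) follows from Proposition \ref{prop:energy} and \eqref{EF}. We prove (i) and (iii) together.

\emph{Step 1: collapse.} By Proposition \ref{prop:energy} and the Cauchy-Schwarz inequality on dyadic intervals, $\int_0^T\sqrt\D<\infty$. By \eqref{flux}, the family $u(t)$ is tight and converges, against bounded continuous functions, to a measure $\mu_T$ of mass $M$. Let $\Sing$ be the finite set of atoms of $\mu_T$ of mass at least $\epsilon_1$.

Every $x_0\notin\Sing$ is the center of a closed ball of $\mu_T$-measure less than $\epsilon_1$. Proposition \ref{prop:eps} then bounds $u$ and $\nabla c$ near $(T,x_0)$. By tightness, these bounds are uniform for large $|x_0|$. The H\"older estimates show that $u(t)$ converges locally uniformly outside $\Sing$ to a continuous function $u^*$, which is positive by the Harnack inequality. Thus
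\begin{equation*}
\mu_T=u^*+\sum_{z\in\Sing}m_z\delta_z .
\end{equation*}
The set $\Sing$ is not empty, because $u$ is unbounded.

\emph{Step 2: good times.} For $T/2\le t<T$ define
\begin{equation*}
\Gamma(t)=(T-t)\D(t)+\int_{2t-T}^T\left(\frac{T-t'}{T-t}\right)^{1/2}\D(t')\,dt' .
\end{equation*}
By Fubini's theorem, Proposition \ref{prop:energy} and a dyadic decomposition of $(t,T)$,
\begin{equation}\label{Gamma}
\int_{T/2}^t\frac{\Gamma(t')}{T-t'}\,dt'\lesssim E(t)+\int_t^T\left(\frac{T-t'}{T-t}\right)^{1/2}\D(t')\,dt'\lesssim\log\frac{2T}{T-t}.
\end{equation}
In particular there are sequences $t_n\nearrow T$ along which $\Gamma$ is bounded. Take any such sequence, fix $z\in\Sing$, and put $r_n=\sqrt{T-t_n}$. For $-2\le s<0$ define
\begin{equation*}
u_n(s,y)=r_n^2u(T+r_n^2s,z+r_ny),\qquad\D_n(s)=r_n^2\D(T+r_n^2s),
\end{equation*}
and let $u_n(0)$ be the corresponding rescaling of $\mu_T$. The quantities $\D_n(-1)$ and $\int_{-2}^0|s|^{1/2}\D_n\,ds$ are bounded. By \eqref{flux} and the Cauchy-Schwarz inequality,
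\begin{equation}\label{equi}
\left|\int\varphi\,(u_n(s')-u_n(s))\right|\le C'\norm{\nabla\varphi}_\infty|s'-s|^{1/4}\qquad(-2\le s,s'\le0),
\end{equation}
with $C'$ independent of $n$. Along a subsequence, $u_n(s)$ therefore converges vaguely to a measure $\nu_s$, uniformly in $s$. We have $\nu_0=m_z\delta_0$. Taking cut-offs $\varphi=\chi(\cdot/R)$ in \eqref{equi} and letting $R\to\infty$, we see that $\nu_s(\R^2)=m_z$ for every $s$.

\emph{Step 3: the limit has no diffuse part.} Call $(s,y)\in(-2,0]\times\R^2$ \emph{regular} if $\nu_s(\{y\})<\epsilon_1$. At each time, all but finitely many points are regular. By \eqref{equi} and Proposition \ref{prop:eps}, $u_n$ and the rescaled drift are bounded, for large $n$, in a neighborhood of each regular point. Hence the regular set is relatively open. On it, $\nu_s$ has a continuous density $v(s,\cdot)$, and $v$ solves a linear equation with locally bounded drift as in \S\ref{sec:linear}.

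Let $Z$ be the set of $s\in(-2,0]$ such that $v(s,\cdot)$ vanishes at all regular points. Suppose that $v$ vanishes at one regular point $(s,y)$. Then it vanishes on a backward cylinder at that point, and by continuity on the top of this cylinder. The zero set of $v(s,\cdot)$ is thus open and closed in the complement of a finite set, which is connected. So $s\in Z$, and the same argument shows that $Z$ contains an interval $(s-\delta,s]$. The set $Z$ is also relatively closed, by continuity of $v$, and it contains $0$. Therefore $Z=(-2,0]$. In particular, $\nu_{-1}$ is a finite sum of atoms.

\emph{Step 4: quantization.} The sequence $u_n(-1)$ is almost stationary. Indeed, the rescaled fields are $r_nJ(t_n,z+r_ny)$ and $r_nh(t_n,z+r_ny)$. The required bounds follow from the bound on $\D_n(-1)$ and from Proposition \ref{prop:c} (iii) with $r=Rr_n$. By Proposition \ref{prop:static}, each atom of $\nu_{-1}$ has mass in $8\pi\mathbb N$. These masses add up to $m_z$, so $m_z=8\pi k_z$ with $k_z\in\mathbb N$. This proves (i).

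\emph{Step 5: resolution into bubbles.} Let $d(t)$ be the infimum of the expression in \eqref{resolution} over all parameters. Apply Steps 2--4 at each point of $\Sing$. Along a subsequence, Proposition \ref{prop:static} provides $k$ bubbles of $u(t_n)$, whose parameters make the last two sums in \eqref{resolution} tend to zero. Put $U_n=u^*+\sum_jQ_{\lambda_j,x_j}$. For fixed $R$, the difference $u(t_n)-U_n$ tends to zero in $L^1$ on the set
\begin{equation*}
\{|x|\le R,\ \operatorname{dist}(x,\Sing)\ge1/R\}\cup\bigcup_jB_{R\lambda_j}(x_j).
\end{equation*}
When $R$ is large, this set carries all but an arbitrarily small part of the mass of $U_n$. Since $u(t_n)$ and $U_n$ are non-negative and both have mass $M$, we get $\norm{u(t_n)-U_n}_1\to0$.

We have shown that $d(t)\to0$ as $t\nearrow T$ within each set $\{\Gamma\le K\}$. By \eqref{Gamma}, the set $\{\Gamma>K\}$ has upper logarithmic density at most $C/K$. Hence $\{d>1/j\}$ has logarithmic density zero for every $j$. Removing $\{d>1/j\}\cap(T_j,T)$ for each $j$, with $T_j\nearrow T$ sufficiently fast, leaves a set $\mathcal T$ of logarithmic density one along which $d\to0$. This proves (iii). \qed

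\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) holds because $u^*>0$. By \eqref{resolution}, the ball $B_{\lambda_j}(x_j)$ has mass at least $4\pi-o(1)$, and $\lambda_j^2=o(T-t)$. This gives (ii). If the solution is radial, then the finite set $\Sing$ is invariant under rotations, so $\Sing=\{0\}$. Moreover $|x_j|\lesssim\lambda_j$, since otherwise disjoint rotated copies of $B_{\lambda_j}(x_j)$ would carry more mass than $M$. The last sum in \eqref{resolution} can then tend to zero only if $k=1$.
\end{proof}

\section{Bounded Domains}\label{sec:domain}
\subsection{Proof of Theorem \ref{thm:domain}}
The global estimates carry over directly, and the local ones carry over after a reflection. Only Lemma \ref{lem:EH} needs an additional argument.

\emph{Global estimates.} After moving the origin of time, $u_0$ is bounded below by a positive constant. The Neumann heat kernel of a smooth bounded domain satisfies the classical bounds \eqref{kernel}. Hence the proofs of Proposition \ref{prop:c} (i), (ii) and Proposition \ref{prop:eps} apply with balls intersected with $\Omega$. The H\"older estimate at the boundary follows from the reflection below. The inequalities \eqref{EF} and \eqref{flux} are unchanged.

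In Lemma \ref{lem:neg} take $\varphi=1$. All boundary terms vanish, and we get $\int_\Omega u^{-a}\lesssim1$. In Proposition \ref{prop:adjoint} impose $\partial_\nu\phi=0$. The Nash and Ladyzhenskaya inequalities acquire lower order terms, which do not affect the first two conclusions, and the third is not needed. The proof of Proposition \ref{prop:lower}, with $\Omega$ in place of $B_1(x_0)$, gives
\begin{equation}\label{lowerOmega}
u(t,x)\ge C^{-1}N(t)^{-C}\qquad\text{on }[T/2,T)\times\overline\Omega .
\end{equation}

\emph{Charts.} Near a boundary point, let $\Psi$ be a conformal map, smooth up to the boundary, from the closed upper half of $B_6$ onto a neighborhood of the point in $\overline\Omega$, which sends the flat side to $\partial\Omega$. Extend $u\circ\Psi$, $c\circ\Psi$, $g\circ\Psi$ and $\omega=|\Psi'|^2$ evenly to $B_6$, keeping the names $u,c,g$. The function $\omega$ is positive and Lipschitz. Near an interior point, use a dilation of $B_6$ and no reflection. By the boundary conditions,
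\begin{equation*}
\omega u_t=\nabla\cdot(\nabla u-u\nabla c),\qquad-\Delta c=\omega u-\omega g\qquad\text{in }B_6 .
\end{equation*}
Since $\omega$ is Lipschitz, the H\"older and Harnack estimates of \cite{AS} apply to the first equation. Let $w=\omega u\mathbf 1_{B_6}$, which has mass at most $2M$. In $B_6$ it satisfies \eqref{static}, with
\begin{equation*}
h=\nabla c-\B*w,\qquad J=\nabla(\log u-c)+\nabla\log\omega,\qquad\int_{B_6}\left(w|J|^2+|\nabla\cdot h|^2\right)\lesssim\D .
\end{equation*}
Consequently Proposition \ref{prop:c} (iii) and Lemma \ref{lem:excess} hold for $w$ on balls centered in $B_3$. Up to a constant, \eqref{flux} holds for $w$ and test functions supported in $B_6$.

\emph{The energy bound.} Fix finitely many charts and a smooth partition of unity $\{\varphi_i\}$ on $\overline\Omega$, with $\varphi_i$ supported in the image of $B_1$ under the $i$-th chart. Suppose that in all these charts, $\int_{B_r(x)}w\le m\le9\pi$ for $x\in B_3$. The inequality \eqref{Green} holds with the Neumann Green function $G$ of $1-\Delta$, and $G(\cdot,y)$ is bounded in $L^2$ uniformly in $y$. In a boundary chart, its even extension solves $-\Delta G=\delta_y+\delta_{\bar y}-\omega G$, where $\bar y$ is the reflection of $y$. So, for $x\in B_1$ and $y\in B_2$,
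\begin{equation*}
G(x,y)\le\frac1{2\pi}\left(\log_+\frac1{|x-y|}+\log_+\frac1{|x-\bar y|}\right)+C,
\end{equation*}
and $G(x,y)\le C$ when $y$ is outside the image of $B_2$. Applying Lemma \ref{lem:HLS} to $w\mathbf 1_{B_2}$, we get
\begin{align*}
\frac12\iint_{\Omega\times\Omega}\varphi_i(x)G(x,y)u(x)u(y)&\le\frac1{8\pi}\iint_{B_2\times B_2}\varphi_i(x)w(x)w(y)\log_+\frac1{|x-y|}+C\\
&\le\frac m{8\pi}\int_\Omega\varphi_iu\log_+u+CrH+C\log\frac2r .
\end{align*}
In an interior chart the same final bound holds, as there is neither an image term nor a doubling of the integrals. Summing over $i$ gives \eqref{EH} with an extra term $CrH$ on the right.

Now repeat Steps 2 and 3 of the proof of Lemma \ref{lem:EN} for $w$ in each chart, with $P=2N(t)$. The bound \eqref{lowerOmega} replaces Step 1. In Step 2 the term $CrH$ is absorbed by $H/4$. In Step 3 we decrease $r=P^{-C}$ so that $rH\le1$. This proves Lemma \ref{lem:EN}, and Proposition \ref{prop:energy} follows as before.

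\emph{Quantization.} Step 1 of \S\ref{sec:final} is unchanged, and produces $u^*$, a finite set $\Sing\subset\overline\Omega$ and masses $m_z$. For $z\in\Sing$, apply Steps 2--4 to $w$ in a chart centered at $z$, decreasing $\epsilon_1$ if necessary. The rescaled charts exhaust $\R^2$, so these steps apply as written. They show that the atom of $\lim_{t\nearrow T}w(t)$ at the origin has mass in $8\pi\mathbb N$. This mass is $m_z$ if $z\in\Omega$, and $2m_z$ if $z\in\partial\Omega$. \qed

\appendix
\section{Appendix: Linear Estimates}\label{apx:linear}
We use the representation
\begin{equation}\label{Duhamel}
c(t)=e^{-\kappa t/\tau}e^{t\Delta/\tau}c_0+\frac1\tau\int_0^te^{-\kappa s/\tau}e^{s\Delta/\tau}u(t-s)\,ds .
\end{equation}
The first term is bounded in $L^2\cap W^{1,\infty}$. For $s\le T$, the kernel $p_s$ of $e^{s\Delta/\tau}$ satisfies
\begin{equation}\label{kernel}
p_s(x,y)+\sqrt s\,|\nabla_xp_s(x,y)|\lesssim s^{-1}e^{-|x-y|^2/(Cs)} .
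\end{equation}

\subsection{Proof of Proposition \ref{prop:c}}
We have $\norm{e^{s\Delta/\tau}u}_q\lesssim s^{-1+1/q}$, whose integral over $(0,T)$ is at most $Cq$. Expanding $e^{b_*c}$ in a power series gives the rest of (i). Part (ii) follows by integrating in $s$ the bounds
\begin{equation*}
\int_{B_r(x_0)}|\nabla e^{s\Delta/\tau}u|\lesssim\min(s^{-1/2},r^2s^{-3/2}),\qquad\norm{\nabla e^{s\Delta/\tau}u}_{3/2}\lesssim s^{-5/6}.
\end{equation*}
For (iii), note that $\int_{B_{2r}(x_0)}|\B*u|\le2Mr$, so $\int_{B_{2r}(x_0)}|h|\lesssim r$ by (ii). The field $h$ is curl free and $\nabla\cdot h=g$. The interior estimate for Poisson's equation bounds the left side of (iii) by $C\norm g_2+Cr^{-2}\int_{B_{2r}(x_0)}|h|$. \qed

\subsection{Proof of Proposition \ref{prop:eps}}
We first claim that for $\rho\le1$,
\begin{equation}\label{gradc}
u\le K\rho^{-2}\text{ on }\Cyl_{2\rho}(t_1,x_1)\quad\Longrightarrow\quad|\nabla c|\lesssim(1+K)\rho^{-1}\text{ on }\Cyl_\rho(t_1,x_1).
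\end{equation}
Indeed, differentiate \eqref{Duhamel} and use \eqref{kernel}. The part of $u$ inside the larger cylinder contributes at most $CK\rho^{-2}\int_0^{4\rho^2}s^{-1/2}ds$. The rest contributes at most $CM\int_0^\infty(s+\rho^2)^{-3/2}ds$.

We now select a point as in \cite{PQS}. Let $d(t,x)=\min(r-|x-x_0|,\sqrt{t-t_0+r^2})$. For $t'<t_0$, let $d^2u$ attain its maximum over $[t_0-r^2,t']\times\overline{B_r(x_0)}$ at $(t_1,x_1)$. Suppose that this maximum is at least $16$. Then $\rho=u(t_1,x_1)^{-1/2}\le d(t_1,x_1)/4$. On $\Cyl_{2\rho}(t_1,x_1)$ we have $d\ge d(t_1,x_1)/2$, and hence $u\le4\rho^{-2}$. By \eqref{gradc} and the H\"older estimate, $u(t_1,\cdot)\ge\frac12\rho^{-2}$ on $B_{\rho/C}(x_1)$. This ball has mass at least $1/C$, which is impossible if $\epsilon_1$ is small. Therefore $d^2u\le16$, so $u\le64r^{-2}$ on $\Cyl_{r/2}(t_0,x_0)$. The gradient bound follows from \eqref{gradc}. \qed

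\subsection{Proof of Proposition \ref{prop:adjoint}}
The equation preserves positivity and mass. Since $\Delta c=g-u\le g$, Ladyzhenskaya's inequality $\norm\phi_4^2\lesssim\norm\phi_2\norm{\nabla\phi}_2$ gives
\begin{equation*}
\frac d{ds}\norm\phi_2^2=-2\norm{\nabla\phi}_2^2+\int\phi^2\Delta c\le-\norm{\nabla\phi}_2^2+C\norm{g(t-s)}_2^2\norm\phi_2^2 .
\end{equation*}
By the definition of $N$, we have $\int_0^s\norm{g(t-s')}_2^2\,ds'\le sN$, which is at most $1$ for $s\le s_0$ if $\epsilon_2\le1$. Nash's inequality $\norm\phi_2^4\lesssim\norm{\nabla\phi}_2^2\norm\phi_1^2$ \cite{Nash} then yields
\begin{equation*}
\norm{\phi(s)}_2^2+\int_{s/2}^s\norm{\nabla\phi}_2^2\lesssim\frac1s\qquad(0<s\le s_0).
\end{equation*}
This gives the first estimate. It also gives $\int_{s/2}^s\int\phi|g|\lesssim\sqrt{sN}$, and summing over $s=2^{-j}s_0$ proves the second.

For the third, the inequality $\norm\phi_3^3\lesssim\norm{\nabla\phi}_2^2\norm\phi_1$ gives $\int_{s/2}^s\norm\phi_3\lesssim s^{1/3}$. Let $\chi$ be a cut-off supported in $B_1(x_0)$ and equal to $1$ on $B_{1/2}(x_0)$. By Proposition \ref{prop:c} (ii), $|\frac d{ds}\int\chi\phi|\lesssim1+\norm\phi_3$. Hence $\int\chi\phi(s_0)\ge1-Cs_0^{1/3}\ge\frac12$, provided $\epsilon_2$ is small. \qed

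\section{Appendix: Properties of Almost Stationary Sequences}\label{apx:static}
Let $u_n$ be almost stationary. In this appendix $n$ is large, the centers of balls lie in a bounded set, and constants may depend on this set and on the sequence. For $0<r\le1$, the rescaled functions
\begin{equation*}
\tilde u=r^2u_n(x_0+r\,\cdot),\qquad\tilde h=rh_n(x_0+r\,\cdot),\qquad\tilde J=rJ_n(x_0+r\,\cdot)
\end{equation*}
again satisfy \eqref{static}. By H\"older's inequality and the embedding $H^1_{loc}\subset L^4_{loc}$,
\begin{equation}\label{zoom}
\|\tilde h\|_{H^1(B_R)}^2+\int_{B_R}\tilde u|\tilde J|^2\le C_R\,r .
\end{equation}
In particular, rescaling about bounded points $x_n$ with radii $r_n\to0$ produces another almost stationary sequence. We call a vague limit of such a rescaled sequence, along a subsequence, a \emph{blow-up limit}.

\subsection{Regions of Small Mass}
\begin{lemma}\label{lem:small}
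There is an absolute constant $\epsilon_0>0$ such that if $r\le 1$ and $\int_{B_{2r}(x_0)}u_n\le\epsilon_0$, then $\|\sqrt{\tilde u}\|_{H^1(B_1)}\lesssim1$. In particular, $\norm{u_n}_{L^2(B_r(x_0))}\lesssim r^{-1}$.
\end{lemma}
\begin{proof}
Drop the tildes. Let $\eta=\chi^2$, where $\chi$ is a cut-off supported in $B_2$ and equal to $1$ on $B_1$. Put $I=\int\eta^2|\nabla u|^2/u$ and $Y=\B*u+h$, so that $\norm Y_{L^{3/2}(B_2)}\lesssim1$. Multiplying \eqref{static} by $\eta^2\nabla u$ and integrating by parts, we get
\begin{equation*}
I=\int\eta^2\nabla u\cdot J+\int\eta^2u^2-\int\eta^2u\,\nabla\cdot h-2\int u\,\eta\nabla\eta\cdot Y .
\end{equation*}
By Sobolev's inequality, $\norm{\eta u}_2^2\le\norm{\nabla(\eta u)}_1^2\le C_2\epsilon_0(1+I)$ with $C_2$ absolute. So the first and third terms are at most $C(1+I)^{1/2}$. Since $u\eta|\nabla\eta|\lesssim u^{1/4}(\eta\sqrt u)^{3/2}$, the last term is at most
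\begin{equation*}
C\norm Y_{L^{3/2}(B_2)}\norm u_1^{1/4}\|\eta\sqrt u\|_{18}^{3/2}\lesssim(1+I)^{3/4}.
\end{equation*}
If $C_2\epsilon_0\le1/2$, we conclude that $I\lesssim1$.
\end{proof}

\begin{lemma}[No mass in necks]\label{lem:neck}
Let $m(r)=\int_{B_r(x_0)}u_n$ and $0<4r_-\le r_+\le1/4$. Suppose that $m(r_-/2)\ge6\pi$ and
\begin{equation*}
\sigma:=\sup_{r_-/2\le r\le2r_+}\big(m(2r)-m(r)\big)\le\frac{\epsilon_0}3 .
\end{equation*}
Then $m(r_+)-m(r_-)\lesssim\sigma+\sqrt{r_+}$.
\end{lemma}
\begin{proof}
Take $x_0=0$ and drop the index $n$. Let $A=\{2r_-\le|x|\le r_+/2\}$ and $m_A=\int_Au$. Apply \eqref{virial} with $X=x\eta(|x|)$, where $\eta=1$ on $A$, $\eta$ is supported in $[r_-,r_+]$, and $|\nabla X|\lesssim1$. The set $A'=\{r_-/2\le|x|\le2r_+\}\setminus A$ has mass at most $4\sigma$. So $\int u\nabla\cdot X\le2m_A+C\sigma$, and pairs with a point in $A'$ contribute $O(\sigma)$ to the double integral.

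The kernel $K_X$ vanishes if neither point is in $A\cup A'$. For $x\in A$ it satisfies
\begin{equation*}
K_X=1\ \ (y\in A),\qquad K_X\ge1-\frac{r_-}{|x|}\ \ (|y|<r_-/2),\qquad|K_X|\le\frac{|x|}{r_+}\ \ (|y|>2r_+).
\end{equation*}
Summing over dyadic annuli gives $\int_Au\,(r_-/|x|+|x|/r_+)\lesssim\sigma$. Hence $\iint K_X\,uu\ge12\pi m_A-C\sigma$, and \eqref{virial} yields
\begin{equation*}
m_A\le C\sigma+\int_{r_-\le|x|\le r_+}u|x|\,(|J|+|h|).
\end{equation*}
The term with $J$ is $O(r_+)$. On an annulus $\{r\le|x|\le2r\}$ with $r_-\le r\le r_+$, Lemma \ref{lem:small} bounds the $L^2$ norm of $u$ by $C/r$, while that of $h$ is at most $C\sqrt r$. Summing over dyadic $r$, the term with $h$ is $O(\sqrt{r_+})$.
\end{proof}

\subsection{Blow-up Limits}
We use the theorem of Chen and Li \cite{ChenLi}: if $-\Delta v=e^v$ in $\R^2$ and $\int e^v<\infty$, then $e^v=Q_{\lambda,y}$ for some $\lambda$ and $y$.

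\begin{lemma}\label{lem:limits}
Let $u_n$ be almost stationary and converge vaguely to $\mu$.
\begin{itemize}
\item[(i)] For each atom $z$ of $\mu$ there are, along a subsequence, $x_n\to z$ and $\lambda_n\to0$ such that $\lambda_n^2u_n(x_n+\lambda_n\,\cdot)\to Q_{1,0}$ in $L^1_{loc}$. In particular, $\mu(\{z\})\ge8\pi$.
\item[(ii)] A blow-up limit which has an atom is a finite sum of atoms.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Sigma$ be the finite set of atoms of $\mu$ of mass at least $\epsilon_0$. By Lemma \ref{lem:small}, $u_n$ converges in $L^q_{loc}(\R^2\setminus\Sigma)$ for every $q<\infty$. In particular, $\mu$ has no other atoms.

The same applies to a blow-up limit $\nu$. Let $\Sigma'$ be its set of atoms and $f$ its density outside $\Sigma'$. Since the masses are bounded, $\B*\tilde u_n\to\B*\nu$ in $L^{3/2}_{loc}$. By \eqref{zoom}, we can pass to the limit in \eqref{static}, multiplied by $\tilde u_n$, and obtain $\nabla f=f\,\B*\nu$ outside $\Sigma'$. Write $\B*\nu=\nabla\Phi$, where $-\Delta\Phi=\nu$. Then $\Phi$ is $C^1$ on the connected set $\R^2\setminus\Sigma'$, so $f=ae^\Phi$ for a constant $a\ge0$. If $\Sigma'$ is empty and $\nu\ne0$, then $\log f$ solves the Liouville equation, and $\nu$ is a bubble.

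For (i), take a closed ball $U$ centered at $z$ which contains no other point of $\Sigma$. Choose $\lambda_n$ and $x_n\in U$ with
\begin{equation*}
\int_{B_{\lambda_n}(x_n)}u_n=\max_{x\in U}\int_{B_{\lambda_n}(x)}u_n=\frac{\epsilon_0}2 .
\end{equation*}
Then $\lambda_n\to0$. Also $x_n\to z$, because $u_n$ is bounded in $L^2_{loc}(\R^2\setminus\Sigma)$. The corresponding blow-up limit is non-zero and has no atom of mass greater than $\epsilon_0/2$. Hence it has no atoms, and it is a bubble. Adjusting $x_n$ and $\lambda_n$, we may take this bubble to be $Q_{1,0}$.

For (ii), apply (i) to the rescaled sequence. An atom $y$ of $\nu$ has mass at least $8\pi$, so $e^\Phi\gtrsim|x-y|^{-4}$ near $y$. Since $f$ is integrable, $a=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:static}}
Let $m=\mu(\{z\})\ge8\pi$. We argue by induction on the integer part of $m/8\pi$, for all almost stationary sequences at once. Take $x_n$ and $\lambda_n$ from Lemma \ref{lem:limits} (i), and write $m_n(r)=\int_{B_r(x_n)}u_n$.

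Call $r_n$ an \emph{intermediate scale} if $\lambda_n\ll r_n\ll1$ and the blow-up limit $\nu$ about $x_n$ with radii $r_n$ charges $\R^2\setminus\{0\}$. Such a limit has total mass at most $m$, and it has an atom of mass at least $8\pi$ at the origin. By Lemma \ref{lem:limits} (ii), it is a finite sum of atoms. Those away from the origin have mass between $8\pi$ and $m-8\pi$, so the induction hypothesis applies to them. If $m<16\pi$ there is no intermediate scale, and no induction hypothesis is needed.

Two intermediate scales whose ratio tends to $0$ or $\infty$ account for disjoint portions of mass, each at least $8\pi$. After finitely many extractions we therefore obtain scales
\begin{equation*}
\lambda_n=r_n^0\ll r_n^1\ll\dots\ll r_n^L\ll r_n^{L+1}=1,
\end{equation*}
where $r_n^1,\dots,r_n^L$ are intermediate, with limits $\nu^1,\dots,\nu^L$, and no subsequence admits a further one. Then, for $0\le l\le L$,
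\begin{equation*}
\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup_{Rr_n^l\le r\le r_n^{l+1}/R}\big(m_n(2r)-m_n(r)\big)=0,
\end{equation*}
since otherwise a diagonal subsequence would give a new intermediate scale. Moreover, $m_n(R\lambda_n)\ge6\pi$ for large $R$ and $n$. Lemma \ref{lem:neck} now gives
\begin{equation*}
\lim_{R\to\infty}\limsup_{n\to\infty}\big(m_n(r_n^{l+1}/R)-m_n(Rr_n^l)\big)=0 .
\end{equation*}
Adding the contributions of all scales, we find
\begin{equation*}
m=8\pi+\sum_{l=1}^L\nu^l(\R^2\setminus\{0\})\in8\pi\mathbb N .
\end{equation*}
The required bubbles are the one at $(x_n,\lambda_n)$ and those which the induction hypothesis provides at the atoms $y\ne0$ of the $\nu^l$. A bubble attached to such an atom has center $x_n+r_n^l(y+o(1))$ and scale $o(r_n^l)$. It is therefore separated from the first bubble and from those attached to other atoms or to other scales. Bubbles attached to the same atom are separated by the induction hypothesis. \qed

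\end{document}
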